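\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\E}{\mathbf E}
\DeclareMathOperator{\Var}{\mathbf{Var}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\newcommand{\tO}{\widetilde O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An $\widetilde O(n^{5/2})$-time FPRAS for the Permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

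\begin{abstract}
We approximate the permanent of an $n\times n$ $0/1$ matrix within relative error $\varepsilon$ in time $\tO(n^{5/2}+n^2\varepsilon^{-2})$. The best previous bound, due to Chen, Guo, Vigoda, and Yang (2026), was $\tO(n^3\varepsilon^{-2})$. The same bound holds for nonnegative matrices, up to a factor polylogarithmic in the bit length of the entries.

We replace most of the annealing schedule by convex optimization. An accelerated method, whose steps are minimum-cost flow computations, finds a scaling of the matrix under which perfect matchings carry an $e^{-O(\sqrt n)}$ fraction of the weight of all matchings. From this scaling, $\tO(\sqrt n)$ annealing steps suffice to learn the hole weights. Given the hole weights, we estimate the permanent in time $\tO(n^2\varepsilon^{-2})$.
\end{abstract}

\section{Introduction}

The permanent of an $n\times n$ matrix $A$ is
\[
\per A:=\sum_{\sigma\in S_n}\prod_{i=1}^nA_{i,\sigma(i)}.
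\]
When $A$ is a $0/1$ matrix, it counts the perfect matchings of a bipartite graph, and exact evaluation is $\#\mathsf P$-complete~\cite{Val79}. The first fully polynomial randomized approximation scheme (FPRAS) is due to Jerrum, Sinclair, and Vigoda~\cite{JSV04}. For constant accuracy, its running time was brought down to $\tO(n^7)$ in~\cite{BSVV08} and to $\tO(n^6)$ in~\cite{CVY26}. Chen, Guo, Vigoda, and Yang~\cite{CGVY26} then reached $\tO(n^3\varepsilon^{-2})$, which is the best bound we know of.

We give a subcubic algorithm, and we lower the coefficient of $\varepsilon^{-2}$ by a factor of $n$.

\begin{theorem}\label{thm:main}
Given an $n\times n$ $0/1$ matrix $A$ and $\varepsilon\in(0,1)$, a randomized algorithm returns $\widehat p$ with
\[
\Pr\bigl[(1-\varepsilon)\per A\le\widehat p\le(1+\varepsilon)\per A\bigr]\ge\frac34
\]
in time $(n^{5/2}+n^2\varepsilon^{-2})\log^{O(1)}(2n/\varepsilon)$.
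\end{theorem}

\begin{corollary}\label{cor:main}
The same guarantee holds for a nonnegative matrix whose nonzero entries lie within a factor $2^\beta$ of each other, where $\beta\ge1$, in time $(n^{5/2}+n^2\varepsilon^{-2})\log^{O(1)}(2n\beta/\varepsilon)$.
\end{corollary}

We charge unit cost for arithmetic operations, comparisons, and evaluations of $\exp$ and $\log$. Unlike its counterpart in~\cite{CGVY26}, Corollary~\ref{cor:main} is not strongly polynomial. The natural goal for this problem is $\tO(n^2\varepsilon^{-2})$, which is nearly linear in the input size at constant accuracy. We attain that bound when $\varepsilon\le n^{-1/4}$. For larger $\varepsilon$ it remains open.

\subsection*{High-level algorithmic contributions}

\paragraph{The annealing bottleneck.}
The algorithm of~\cite{CGVY26} learns $n$ hole weights, called anchor weights, at each of $\tO(n)$ temperatures, and spends $\tO(n^2)$ time on each. The schedule is long because the logarithm of the permanent varies by $\tO(n)$ along it. We shorten it by starting closer to the target.

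Let $B$ be obtained from $A$ by scaling rows and columns so that every row sums to one. Give a matching with $j$ unmatched rows its $B$-weight times $t^{2j}$. The total weight is at least $\per B$, and we call the logarithm of the ratio the \emph{gap} of $B$ at temperature $t$. Some scaling has gap $\tO(nt)$. If we know such a scaling, then $\tO(nt)$ annealing steps lead to the anchor weights.

\paragraph{Cost of the three phases.}
Phase~1 finds a scaling with gap $\tO(nt)$, Phase~2 learns anchor weights from it, and Phase~3 estimates the permanent. For $t\approx n^{-1/2}$, the cost is
\[
\underbrace{\tO(1/t)\cdot\tO(n^2+n/t^2)}_{\text{Phase 1}}
+\underbrace{\tO(nt)\cdot\tO(n^2)}_{\text{Phase 2}}
+\underbrace{\tO(n^2\varepsilon^{-2})}_{\text{Phase 3}}
=\tO(n^{5/2}+n^2\varepsilon^{-2}).
\]
Phase~3 anneals only in $t$ and keeps the matrix fixed. Samples with many holes are cheap, and few samples with few holes are needed. Most of our work concerns Phase~1.

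\paragraph{Acceleration in a sampled metric.}
The gap is convex in the logarithms of the scaling factors, but these may have to move by $nt$ or more. We therefore measure steps on edges instead of vertices, and we truncate tiny edge weights. The symmetric difference of two random matchings has components of length $\tO(1/t)$. This makes the objective $\tO(1/t)$-smooth in the norm defined by the current edge marginals (Lemma~\ref{lem:smooth}).

An accelerated method should then need only $\tO(1/t)$ rounds. The difficulty is that the norm changes from round to round. We regularize by a logarithmic barrier weighted by the sampled marginals. We cancel the effect of the changing weights by adding the same barrier to the field from which we sample.

\paragraph{Few samples per round.}
A round can afford about $\sqrt n$ samples, although there are $n^2$ marginals and the edges of one sample are strongly correlated. Lemma~\ref{lem:dev} shows that this is enough. Uniformly over all scalings, the sampling error is at most a small fraction of the squared step length, plus $\tO(n/N)$ for $N$ samples. The proof combines an expander decomposition with matrix concentration.

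\paragraph{Earlier work that we build on.}
From~\cite{CGVY26} we take the assignment dynamics, the bounds for a balanced scaling, and the refinement of anchor weights. Dong and Jain~\cite{DJ26} and Kudria, Luo, and Majid~\cite{KLM26} minimized the partition function of all matchings over suitably bounded weights to approximate the permanent deterministically within $(1+\varepsilon)^n$ and $e^{o(n)}$, respectively. Our objective is of the same kind. Our iteration follows Nesterov's accelerated scheme~\cite{Nes05}. Weighting the regularizer by the current marginals adapts Sherman's area-convex regularizer~\cite{She17}; see also~\cite{CST21}. For counting all matchings at a fixed activity, Miao and Yin~\cite{MY26} obtained time $\tO(n^2\varepsilon^{-2})$.

\paragraph{Organization.}
Section~\ref{sec:prelim} states the results we quote, and Section~\ref{sec:frame} states the guarantees of the three phases. Section~\ref{sec:scale} presents Phase~1 using two estimates that are proved in Section~\ref{sec:estimates}. Section~\ref{sec:sampling} analyzes the sampler. Section~\ref{sec:final} treats Phases~2 and~3 and proves the main results.

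\section{Preliminaries}\label{sec:prelim}

Until Section~\ref{sub:main}, the entries of $A$ lie in $[e^{-b},1]$, where $b\ge1$. Put
\[
\Lambda:=2+2b+\log n,\qquad L:=\lceil4\log(n\Lambda/\varepsilon)\rceil.
\]
The notation $\tO$ hides powers of $L$. We assume that $n$ exceeds a sufficiently large fixed power of $L$. Otherwise, the algorithm of~\cite[Corollary~2]{CGVY26} already takes time $\tO(\varepsilon^{-2})$.

Let $V_1$ and $V_2$ be the rows and the columns, and let $E=V_1\times V_2$. We identify a matching $M\subseteq E$ with its $0/1$ matrix. We write $j(M):=n-|M|$, and $u\notin M$ when row $u$ is unmatched. For a positive matrix $W$, let $W(M):=\prod_{e\in M}W_e$. Let $\pi_W$ be the distribution on all matchings proportional to $W(M)$, and put $h(W):=\E_{\pi_W}j$. For a positive row-stochastic matrix $B$, define
\[
\gap_t(B):=\log\frac{\sum_MB(M)\,t^{2j(M)}}{\per B}.
\]

By the Heilmann--Lieb theorem~\cite{HL72}, there are numbers $\zeta_i>0$, depending on $W$, such that
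\[
\sum_MW(M)y^{j(M)}=\per W\prod_{i=1}^n(1+\zeta_iy).
\]
Under $\pi_W$, the variable $j$ is therefore a sum of independent Bernoulli variables with means $\zeta_i/(1+\zeta_i)$. Consequently, for $s\le1\le\gamma$,
\begin{gather}
\Var_{\pi_W}j\le h(W)\le\log\frac{\sum_MW(M)}{\per W},\qquad h(sW)\le\frac{h(W)}s,\label{eq:holes}\\
\sum_M\frac{\pi_W(M)^2}{\pi_{\gamma W}(M)}=\E_{\pi_W}[\gamma^j]\,\E_{\pi_W}[\gamma^{-j}]\le e^{(\gamma-1)^2h(W)}.\label{eq:warm}
\end{gather}

Fix an anchor row $r$ of a positive matrix $C$, and let $C^{r,v}$ be $C$ without row $r$ and column $v$. The \emph{ideal anchor weights} are the numbers $\per C/\per C^{r,v}$ for $v\in V_2$. Weights are \emph{rough} if they are within a factor $2$ of the ideal ones, and \emph{accurate} if they are within a factor $\sqrt2$.

\begin{fact}[{\cite[Lemmas~17 and~42]{CGVY26}}]\label{fact:balance}
Divide each column of a positive matrix by its rough anchor weight, and normalize the rows to obtain $B$. Then the numbers $\zeta_i$ of $B$ sum to at most $8n^2$. Moreover, for an absolute constant $C_H\ge1$ and every $a>0$,
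\[
h(aB)\le H(a):=C_H\bigl(1+\min\{n,n/\sqrt a\}\bigr).
\]
\end{fact}

For such a matrix $B$, we have $\gap_{1/n}(B)\le8$, and the derivative of $\gap_t(B)$ in $\log t$ is $2h(B/t^2)$. Hence
\begin{equation}\label{eq:idealgap}
\gap_t(B)=O(nt+\log n)\qquad(1/n\le t\le2).
\end{equation}

\begin{fact}[{\cite[Lemmas~8 and~19, Sections~4.5 and~7]{CGVY26}}]\label{fact:refine}
Given a positive matrix and rough anchor weights, one can compute accurate anchor weights with probability $1-\delta$ in time $O(n^2\log^3n\log(n/\delta))$.
\end{fact}

An \emph{assignment} is a map $\sigma:V_1\to V_2\cup\{*\}$. Let $\mathsf{cr}(\sigma):=\sum_{v\in V_2}(|\sigma^{-1}(v)|-1)_+$. Assignments with $\mathsf{cr}=0$ are matchings. Given $W$ and $J>0$, the \emph{assignment dynamics} resamples row $u$ at rate $1+J$ if it shares its column with another row, and at rate $1$ otherwise. The new value is $*$ or $v$ with probabilities proportional to $1$ and $W_{uv}$.

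\begin{fact}[{\cite[Corollary~47 and Proposition~15]{CGVY26}}]\label{fact:dyn}
The assignment dynamics is reversible with respect to
\[
\nu(\sigma)\propto(1+J)^{-\mathsf{cr}(\sigma)}\prod_{u:\sigma_u\ne*}W_{u,\sigma_u},
\]
and its spectral gap is at least $1$. After $O(n^2)$ preprocessing, shared by all scalar multiples of $W$, a run with $Q$ resamplings takes time $O(n+Q\log n)$.
\end{fact}

\begin{fact}[{\cite[Theorem~1.4]{BLL21}, \cite{BNW22}}]\label{fact:flow}
Consider a digraph with $n'$ vertices, $m'$ arcs, and integer capacities and costs of magnitude at most $U$. A minimum-cost flow can be found with high probability in time $(m'+n'^{3/2})\log^{O(1)}(n'U)$. Optimal dual potentials can then be found within the same time, by a shortest-path computation in the residual graph.
\end{fact}

\section{The three-phase framework}\label{sec:frame}

All three phases sample from distributions $\pi_W$. We cannot afford independent runs, and the following weaker property suffices.

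\begin{definition}\label{def:near}
Random matchings $M_1,\dots,M_m$ are \emph{nearly independent samples} from $\pi_1,\dots,\pi_m$ if, for all complex-valued functions $f_i$ with $|f_i|\le1$,
\[
\Bigl|\E\prod_if_i(M_i)-\prod_i\E_{\pi_i}f_i\Bigr|\le e^{-10L^2}.
\]
\end{definition}

\begin{lemma}\label{lem:sampler}
Let $W_1,\dots,W_m$ be scalar multiples of one positive matrix, with $W_{i+1}=\gamma_iW_i$, $\gamma_i\ge1$, and $(\gamma_i-1)^2h(W_i)\le1$. Let $a_i\le e^L$ bound the row sums of $W_i$, and suppose that $a_1\le1/n$ and $m\le e^L$. Then nearly independent samples from $\pi_{W_1},\dots,\pi_{W_m}$ can be drawn in expected time
\[
\tO\Bigl(n^2+\sum_i\bigl(n+a_i(1+h(W_i))\bigr)\Bigr).
\]
In particular, if $W$ has row sums at most $a\in[1,n^2]$, then $N\le n^2$ nearly independent samples from $\pi_W$ take expected time
\begin{equation}\label{eq:batch}
\tO\bigl(n^2+(\sqrt n+N)(n+a(1+h(W)))\bigr).
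\end{equation}
\end{lemma}

The three phases have the following guarantees.

\begin{lemma}[Phase 1]\label{lem:one}
There are $t\in[n^{-1/2}L^{-O(1)},1]$ and an algorithm with expected time $\tO(n^{5/2})$ that scales the rows and columns of $A$ to a row-stochastic matrix $B$, such that $\gap_t(B)\le\sqrt n/10$ with probability at least $0.99$.
\end{lemma}

\begin{lemma}[Phase 2]\label{lem:two}
Given such $t$ and $B$ with $\gap_t(B)\le\sqrt n/10$, an algorithm with expected time $\tO(n^{5/2})$ returns a positive $2n\times2n$ matrix $C$ with
\[
\per B\le\per C/n!\le(1+\varepsilon/10)\per B.
\]
It also returns anchor weights for $C$ that are rough with probability at least $0.99$.
\end{lemma}

\begin{lemma}[Phase 3]\label{lem:three}
Given a positive matrix of order $n$ or $2n$ with rough anchor weights, its permanent can be estimated within relative error $\varepsilon/2$, with probability at least $0.95$, in expected time $\tO(n^2\varepsilon^{-2})$.
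\end{lemma}

\section{Phase 1: learning a scaling}\label{sec:scale}

Fix a temperature $t\in[1/n,1]$. We vary it only in Section~\ref{sub:time}.

\subsection{The convex objective}

For potentials $z\in\mathbb R^{V_1\cup V_2}$, define
\[
\ell_{uv}(z):=1-\log A_{uv}+z_u-z_v,\qquad
c(z):=\sum_{u\in V_1}z_u-\sum_{v\in V_2}z_v.
\]
We call $\ell_e(z)$ the \emph{slack} of $e$. The matrix $A_z$ with entries $e^{1-\ell_e(z)}$ is a scaling of $A$, and $\per A=e^{c(z)}\per A_z$. We optimize over
\[
\cK:=\{z:1\le\ell_e(z)\le\Lambda\text{ for all }e\in E\}.
\]
This set contains $0$. For $z,z'\in\cK$, define the truncated field, the barrier, and the squared distance by
\[
\psi_e(z):=1-\min\{\ell_e(z),L\},\qquad
R_e(z):=\log\frac{\Lambda}{\ell_e(z)},\qquad
d_e(z,z'):=\min\Bigl\{1,\log^2\frac{\ell_e(z)}{\ell_e(z')}\Bigr\}.
\]
The functions $\psi_e$ and $R_e$ are convex, with values in $[-L,0]$ and $[0,L]$, respectively. The function $\sqrt{d_e}$ satisfies the triangle inequality, and
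\begin{equation}\label{eq:lip}
|\psi_e(z)-\psi_e(z')|,\ |R_e(z)-R_e(z')|\le L\sqrt{d_e(z,z')}.
\end{equation}

Put $\iota(z):=(\psi(z),c(z))$. A \emph{state} $x=(\theta,c)$ is a convex combination of points $\iota(z)$ with $z\in\cK$. We keep track of the same combination $z_x$ of the potentials. Then $c=c(z_x)$ and $\theta\ge1-\ell(z_x)$.

Let $r_u(\theta):=\sum_ve^{\theta_{uv}}$ and $B(\theta)_{uv}:=e^{\theta_{uv}}/r_u(\theta)$. For $w=(\theta,c,\kappa)$, where $\kappa\in\mathbb R^E$ is an auxiliary field, define
\[
F(w):=c+\log\sum_M\prod_{e\in M}e^{\theta_e-\kappa_e}\prod_{u\notin M}t^2r_u(\theta),
\qquad
\Gamma(x):=F(x,0)-\log\per A.
\]
Expanding the factors $r_u$ shows that $F$ is convex, increasing in $\theta$, and decreasing in $\kappa$. Its summands are proportional to $\pi_{W(w)}$, where
\[
W(w)_e:=t^{-2}e^{-\kappa_e}B(\theta)_e.
\]
Let $P(w)_e$ and $\rho(w)_u$ be the probabilities, under $\pi_{W(w)}$, that $e\in M$ and that $u\notin M$. Then
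\[
\nabla_\kappa F=-P,\qquad \nabla_\theta F=\Pi:=P+\diag(\rho)B(\theta).
\]
We write $D(w',w):=F(w')-F(w)-\ip{\nabla F(w)}{w'-w}\ge0$.

\begin{lemma}\label{lem:objective}
Let $x=(\theta,c)$ be a state.
\begin{enumerate}
\item[(a)] The row normalization $B$ of $A_{z_x}$ satisfies $\gap_t(B)\le\Gamma(x)$.
\item[(b)] If the $\theta$- and $\kappa$-coordinates of $w$ are within $\sigma$ of those of $(x,0)$, then $h(W(w))\le\Gamma(x)+6n\sigma$.
\item[(c)] Some $z^*\in\cK$ has $\Gamma(\iota(z^*))=O(nt+\log n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $\theta'$, we have
\[
F(\theta',c,0)=c+\log\per(e^{\theta'})+\gap_t(B(\theta')).
\]
Taking $\theta'=1-\ell(z_x)\le\theta$ and using monotonicity gives (a). Taking $\theta'=\theta$ gives $\gap_t(B(\theta))\le\Gamma(x)$. The matrix $W(w)$ is within a factor $e^{3\sigma}$ of $B(\theta)/t^2$ entrywise, so \eqref{eq:holes} gives (b).

For (c), let $B^*$ be the matrix of Fact~\ref{fact:balance} built from $A$ and its ideal anchor weights. The numbers $\per A^{r,v}$ are within a factor $e^b$ of each other, so $e^{-2b}/n\le B^*_e\le1$. Thus $B^*=A_{z^*}$ for some $z^*\in\cK$.

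Put $\eta:=e^{1-L}$, so that $e^{\psi_e(z^*)}\le B^*_e+\eta$ and $n\eta\le t^2$. Expand the products in $F$ using this bound, and group the terms by the set of edges that contribute $B^*_e$. Every row outside that set contributes at most $t^2(1+n\eta)+n\eta\le4t^2$. Hence $\Gamma(\iota(z^*))\le\gap_{2t}(B^*)$, and \eqref{eq:idealgap} applies.
\end{proof}

\subsection{Two estimates}

The following lemmas are proved in Section~\ref{sec:estimates}. Squares of vectors are taken entrywise.

\begin{lemma}[Smoothness]\label{lem:smooth}
There is an absolute constant $C_0$ with the following property. Let $w,w'$ have $\kappa$-coordinates at least $-1$. Let $\alpha$ and $\beta$ be the differences of their $\theta$- and $\kappa$-coordinates, and suppose that $\|\alpha\|_\infty,\|\beta\|_\infty\le\sigma\le t/(C_0L)$. Then
\begin{align}
\ip{P(w')}{y}&\le2\ip{P(w)}{y}+n^{-5}\qquad\text{for all }y\in[0,1]^E,\label{eq:stable}\\
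D(w',w)&\le C_0\Bigl(\frac Lt\ip{P(w)}{\alpha^2+\beta^2}+n\sigma^2\Bigr).\label{eq:smooth}
\end{align}
\end{lemma}

\begin{lemma}[Uniform deviation]\label{lem:dev}
Let $\widehat P$ be the average of $N\le n$ nearly independent samples from a distribution on matchings with edge marginals $P$. Fix $z^0\in\cK$, $\Phi\in\{\psi,R\}$, and $\epsilon_0\in(0,1]$. Then
\[
\E\sup_{z\in\cK}\Bigl(\bigl|\ip{\widehat P-P}{\Phi(z)-\Phi(z^0)}\bigr|-\epsilon_0\ip{P}{d(z,z^0)}\Bigr)=\tO\Bigl(\frac n{\epsilon_0N}\Bigr).
\]
\end{lemma}

\subsection{The accelerated iteration}

Let $\epsilon_0>0$ be a sufficiently small absolute constant, and set
\[
\tau:=\epsilon_0t/L^3,\qquad N:=\lceil1/t\rceil.
\]
Start from a state $x_0$, with $z_0:=0$ and $\Psi_0:=0$. Round $s=1,2,\dots$ consists of the following steps.
\begin{enumerate}
\item Put $w_s:=\bigl((1-\tau)x_{s-1}+\tau\iota(z_{s-1}),\ \tau R(z_{s-1})\bigr)$.
\item Draw $N$ nearly independent samples from $\pi_{W(w_s)}$, using fresh randomness. Let $\widehat P_s$ and $\widehat\rho_s$ be the empirical versions of $P_s:=P(w_s)$ and $\rho_s:=\rho(w_s)$. Substitute them into the formula for $\Pi_s:=\Pi(w_s)$ to obtain $\widehat\Pi_s$.
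\item Put $\Psi_s(z):=(1-\tau)\Psi_{s-1}(z)+\tau\bigl(c(z)+\ip{\widehat\Pi_s}{\psi(z)}\bigr)$.
\item Let $z_s\in\cK$ minimize $\Psi_s(z)+\tau\ip{\widehat P_s}{R(z)}$ up to additive error $\tau nt$.
\item Put $x_s:=(1-\tau)x_{s-1}+\tau\iota(z_s)$.
\end{enumerate}

\begin{proposition}\label{prop:conv}
There is $K=L^{O(1)}$, independent of $t$, such that for every $s\ge0$,
\[
\E\Gamma(x_s)\le2(1-\tau/2)^s\,\Gamma(x_0)+2Knt.
\]
\end{proposition}

\begin{proof}
Put
\[
v_s:=(x_s,\tau R(z_s)),\quad
\delta_s:=R(z_s)-R(z_{s-1}),\quad
d_s:=d(z_s,z_{s-1}),\quad
\Delta_s:=\ip{P_s}{d_s}.
\]
The $\theta$- and $\kappa$-coordinates of $w_{s-1},v_{s-1},w_s,v_s$ are within $3\tau L$ of each other, so Lemma~\ref{lem:smooth} applies to any two of these points. Constants in $O(\cdot)$ do not depend on $\epsilon_0$.

Let $T_s$ be the tangent affine function of $F$ at $w_s$, and define
\[
f_s(z):=T_s\bigl(\iota(z),\tau R(z_{s-1})\bigr),\qquad
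\widehat f_s(z):=f_s(z)+\ip{\widehat\Pi_s-\Pi_s}{\psi(z)-\psi(z_{s-1})}.
\]
Up to an additive constant, $\widehat f_s(z)$ equals $c(z)+\ip{\widehat\Pi_s}{\psi(z)}$. Constants do not affect the algorithm, so we may assume that
\[
\Psi_0=\log\per A,\qquad \Psi_s=(1-\tau)\Psi_{s-1}+\tau\widehat f_s.
\]
Each $\Psi_s$ is convex. We bound $\cE_s:=F(v_s)-\Psi_s(z_s)$ in four steps, and then compare $z_s$ with $z^*$.

\medskip\noindent\emph{1. The change in $F$.}
We have $v_s=(1-\tau)v_{s-1}+\tau(\iota(z_s),\tau R(z_{s-1}))+(0,0,\tau\delta_s)$. Evaluating $T_s$ on both sides gives
\begin{equation}\label{eq:upper}
F(v_s)=(1-\tau)\bigl(F(v_{s-1})-D(v_{s-1},w_s)\bigr)+\tau f_s(z_s)-\tau\ip{P_s}{\delta_s}+D(v_s,w_s).
\end{equation}
The fields of $v_s-w_s$ are $\tau(\psi(z_s)-\psi(z_{s-1}))$ and $\tau\delta_s$. By \eqref{eq:lip} and \eqref{eq:smooth},
\begin{equation}\label{eq:quad}
D(v_s,w_s)=\tau\,O(\epsilon_0\Delta_s+nt).
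\end{equation}

\medskip\noindent\emph{2. The change in $\Psi$.}
Let $s\ge2$ and $\bar z:=(z_s+z_{s-1})/2$. Convexity and the approximate optimality of $z_{s-1}$ give
\begin{align*}
\Psi_{s-1}(z_s)&\ge2\Psi_{s-1}(\bar z)-\Psi_{s-1}(z_{s-1})\\
&\ge\Psi_{s-1}(z_{s-1})+2\tau\ip{\widehat P_{s-1}}{R(z_{s-1})-R(\bar z)}-2\tau nt.
\end{align*}
On every edge,
\[
2\bigl(R(z_{s-1})-R(\bar z)\bigr)
=-\delta_s+2\log\cosh\Bigl(\frac12\log\frac{\ell(z_s)}{\ell(z_{s-1})}\Bigr)
\ge-\delta_s+\frac{d_s}5.
\]

Let $X_s\ge0$ be the sum of the two suprema in Lemma~\ref{lem:dev} for the samples of round $s$, with $z^0=z_{s-1}$. This base point is determined before the samples are drawn, so $\E X_s=\tO(nt)$. We use the samples of round $s-1$ at the points $z_{s-1}$ and $\bar z$. Since $d(\bar z,z_{s-2})\le2d_s+2d_{s-1}$, \eqref{eq:stable} yields
\[
\bigl|\ip{\widehat P_{s-1}-P_{s-1}}{R(z_{s-1})-R(\bar z)}\bigr|
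\le2X_{s-1}+O(\epsilon_0)(\Delta_s+\Delta_{s-1})+1.
\]
Also $\ip{P_{s-1}}{d_s}\ge\Delta_s/2-1$ by \eqref{eq:stable}. Therefore
\begin{equation}\label{eq:lower}
\begin{aligned}
\Psi_{s-1}(z_s)\ge{}&\Psi_{s-1}(z_{s-1})-\tau\ip{P_{s-1}}{\delta_s}+\frac\tau{10}\Delta_s\\
&-\tau\,O\bigl(\epsilon_0(\Delta_s+\Delta_{s-1})+X_{s-1}+nt\bigr).
\end{aligned}
\end{equation}

\medskip\noindent\emph{3. Cancelling the barrier terms.}
The terms containing $\delta_s$ in \eqref{eq:upper} and \eqref{eq:lower} nearly cancel. To bound their difference, let $y\in\mathbb R^E$ and write $v+y$ for $v$ with $y$ added to its $\kappa$-coordinate. The inequality $D(v+y,w)\ge0$ rearranges to
\[
\ip{P(v)-P(w)}{y}\le D(v,w)+D(v+y,v).
\]
Apply this with $v=v_{s-1}$, once for $(w,y)=(w_{s-1},-\tau\delta_s)$ and once for $(w,y)=(w_s,2\tau\delta_s)$. In both cases, \eqref{eq:lip} and Lemma~\ref{lem:smooth} give $D(v+y,v)=\tau\,O(\epsilon_0\Delta_s+nt)$. Add the first inequality to half of the second, and use \eqref{eq:quad} for $D(v_{s-1},w_{s-1})$. The result is
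\begin{equation}\label{eq:drift}
\tau\ip{P_{s-1}-P_s}{\delta_s}\le\tfrac12D(v_{s-1},w_s)+\tau\,O\bigl(\epsilon_0(\Delta_s+\Delta_{s-1})+nt\bigr).
\end{equation}

\medskip\noindent\emph{4. The recursion.}
By the definitions of $X_s$ and $\widehat\Pi_s$,
\[
f_s(z_s)-\widehat f_s(z_s)\le X_s+\epsilon_0\Delta_s+L\|\widehat\rho_s-\rho_s\|_1.
\]
Combine this with \eqref{eq:upper}--\eqref{eq:drift}, using $\tau\le1/2$ and $\tau|\ip{P_{s-1}}{\delta_s}|\le\tau nL\le nt$. For $s\ge2$, we obtain
\[
\cE_s\le(1-\tau)\cE_{s-1}-\frac\tau{20}\Delta_s+O(\epsilon_0)\tau(\Delta_s+\Delta_{s-1})+\tau\xi_s,
\]
where $\xi_s:=O(X_s+X_{s-1}+nt)+L\|\widehat\rho_s-\rho_s\|_1$. Choose $\epsilon_0$ so that the factor $O(\epsilon_0)$ is at most $1/80$. Then $\cE'_s:=\cE_s+\tau\Delta_s/40$ satisfies
\begin{equation}\label{eq:rec}
\cE'_s\le(1-\tau)\cE'_{s-1}+\tau\xi_s.
\end{equation}
For the first round, \eqref{eq:upper} and \eqref{eq:quad} give $\cE'_1\le(1-\tau)\Gamma(x_0)+O(nt)$.

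Condition on the history before round $s$, and put $h:=h(W(w_s))=\|\rho_s\|_1$. By Cauchy--Schwarz,
\[
L\,\E\|\widehat\rho_s-\rho_s\|_1\le L\sqrt{nh/N}+1\le h/8+2L^2nt+1.
\]
Write $G_s:=\E\Gamma(x_s)$. Lemma~\ref{lem:objective}(b) now gives $\E\xi_s\le G_{s-1}/8+\tO(nt)$.

\medskip\noindent\emph{5. Comparison with $z^*$.}
By convexity of $F$ and its monotonicity in $\kappa$,
\[
f_i(z^*)\le F(\iota(z^*),0)\le\log\per A+\tO(nt).
\]
Since $z^*$ is fixed and $z_{i-1}$ is determined before round $i$, we have $\E\widehat f_i(z^*)\le\E f_i(z^*)+1$. Hence $\E\Psi_s(z^*)\le\log\per A+\tO(nt)$.

The choice of $z_s$ and the bounds $0\le R\le L$ give $\Psi_s(z_s)\le\Psi_s(z^*)+2nt$. Moreover, $F(x_s,0)\le F(v_s)+\tau nL$. Thus $G_s\le\E\cE'_s+\tO(nt)$, and unrolling \eqref{eq:rec} yields
\[
G_s\le(1-\tau)^sG_0+\frac18\sum_{i=1}^s\tau(1-\tau)^{s-i}G_{i-1}+Knt
\]
for some $K=L^{O(1)}$. The proposition follows by induction, because
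\[
\sum_{i=1}^s\tau(1-\tau)^{s-i}(1-\tau/2)^{i-1}\le2(1-\tau/2)^s.\qedhere
\]
\end{proof}

\subsection{Running time}\label{sub:time}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
Start from $\iota(0)$, for which $\Gamma\le n(b+\log2n)\le n\Lambda$ at $t=1$. For $t=1,\frac12,\frac14,\dots$, run $\lceil2L/\tau\rceil$ rounds, starting each stage from the last state of the preceding one. Decreasing $t$ does not increase $\Gamma$. By Proposition~\ref{prop:conv} and induction, each stage ends with $\E\Gamma\le3Knt$. After the first stage, $\E\Gamma=\tO(nt)$ also holds in every round.

Stop after the first stage with $t\le1/(3000K\sqrt n)$. Lemma~\ref{lem:objective}(a) and Markov's inequality give the asserted bound on the gap. There are $\tO(\sqrt n)$ rounds in all, so it remains to implement a round in expected time $\tO(n^2)$.

The rows of $W(w_s)$ sum to at most $t^{-2}$. Also $\E h(W(w_s))=\tO(nt)$, by Lemma~\ref{lem:objective}(b) and, in the first stage, by $h\le n$. By \eqref{eq:batch}, sampling costs
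\[
\tO\bigl(n^2+(\sqrt n+1/t)\,n/t\bigr)=\tO(n^2).
\]

For Step~4, replace $R_e$ by its piecewise linear interpolation at the slacks $(1+\sqrt t)^i$. This uses $O(L/\sqrt t)$ pieces and changes $R_e$ by at most $t/8$. Only the at most $nN$ edges in the support of $\widehat P_s$ need these pieces. The objective becomes a multiple of $c(z)$ plus $\tO(n^2+nt^{-3/2})=\tO(n^2)$ terms of the form $g\cdot(z_v-z_u-k)_+$ with $g\ge0$. The constraints defining $\cK$ are difference constraints. This linear program is dual to a minimum-cost flow problem with one arc for each term and each constraint.

To remove parallel arcs, split each row into $\tO(n^{1/4})$ copies joined in both directions by free arcs. There are then $\tO(n^{5/4})$ vertices. Round all data to multiples of $(n\Lambda)^{-10}$, rounding the constraints inward. The point with $z=1/2$ on $V_1$ and $z=0$ on $V_2$ satisfies every constraint with margin $1/2$, so rounding changes the optimum by less than $\tau nt/4$. Fact~\ref{fact:flow} now gives $z_s$ in time $\tO(n^2+n^{15/8})$. The potentials certify optimality, so an unsuccessful call can be repeated.
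\end{proof}

\section{Proofs of the two estimates}\label{sec:estimates}

\subsection{Short components and smoothness}

The first lemma is a weighted form of the decay of correlations for matchings; compare~\cite{BGKNT07,KLM26}.

\begin{lemma}\label{lem:short}
Let $W$ have row sums at most $a:=e/t^2$, and let $M,M'\sim\pi_W$ be independent. With probability at least $1-n^{-10}$, every component of $M\oplus M'$ has $O(L/t)$ edges.
\end{lemma}

\begin{proof}
For a vertex set $S$, let $Z(S)$ be the total weight of the matchings avoiding $S$. For a simple path $x_0,\dots,x_k$, put
\[
q_i:=\frac{Z(\{x_0,\dots,x_i\})}{Z(\{x_0,\dots,x_{i-1}\})}\le1.
\]
The probability that this path is a component equals
\[
2\prod_{i<k}W_{x_ix_{i+1}}\prod_{i\le k}q_i^2
\le2\prod_{i<k}\bigl(W_{x_ix_{i+1}}\,q_i\,q_{i+1}\bigr).
\]
Conditioning on the partner of $x_i$ gives $1/q_i=1+S$, where $S:=\sum_{x_{i+1}}W_{x_ix_{i+1}}q_{i+1}$. The factors in the last product are therefore the transition probabilities of a self-avoiding walk that is killed at $x_i$ with probability $q_i$.

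If $x_i$ is a row, Cauchy--Schwarz shows that the walk survives both $x_i$ and $x_{i+1}$ with probability
\[
q_i\sum_{x_{i+1}}W_{x_ix_{i+1}}q_{i+1}(1-q_{i+1})
\le\frac{S-S^2/a}{1+S}\le1-\frac1{1+\sqrt a}.
\]
Hence a path component of length $k$ starts at $x_0$ with probability at most $2(1-1/(1+\sqrt a))^{k/2-1}$. A cycle is a component with probability at most $a$ times that of the path obtained by deleting one of its edges. Summing over $x_0$ and $k$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Move along the segment from $w$ to $w'$, parametrized by $[0,1]$. Lemma~\ref{lem:short} applies at every point. At the current point, put
\[
Y(M):=\ip{\alpha-\beta}{M}+\sum_{u\notin M}\sum_vB(\theta)_{uv}\alpha_{uv}.
\]
Differentiating along the segment gives
\[
\ip{P}{y}'=\Cov\bigl(\ip yM,Y\bigr),\qquad F''\le\Var Y+n\sigma^2.
\]

Let $M,M'$ be independent samples. For a statistic $X$ that is a sum over edges and unmatched rows, let $X(\mathcal C)$ be the contribution of a component $\mathcal C$ of $M\oplus M'$ to $X(M)-X(M')$. Exchanging $M$ and $M'$ on one component preserves their joint law and negates that contribution. Thus
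\[
\Cov(X,Y)=\frac12\E\sum_{\mathcal C}X(\mathcal C)Y(\mathcal C).
\]
A component contains at most two unmatched rows, so
\[
|Y(\mathcal C)|\le\sum_{e\in\mathcal C}|\alpha_e-\beta_e|+2\sigma\le4\sigma|\mathcal C|.
\]

By Lemma~\ref{lem:short}, $|\ip Py'|\le O(\sigma L/t)\ip Py+O(n^{-8})$. For large $C_0$, the coefficient $O(\sigma L/t)$ is at most $1/2$. Gr\"onwall's inequality then gives \eqref{eq:stable}, at every point of the segment.

Next, $Y(\mathcal C)^2\le2|\mathcal C|\sum_{e\in\mathcal C}(\alpha_e-\beta_e)^2+8\sigma^2$, and there are at most $n$ components. Therefore
\[
F''\le O(L/t)\ip{P}{\alpha^2+\beta^2}+O(n\sigma^2).
\]
Apply \eqref{eq:stable} with $y=(\alpha^2+\beta^2)/(2\sigma^2)$ to replace $P$ by $P(w)$. Integrating twice gives \eqref{eq:smooth}.
\end{proof}

\subsection{The uniform deviation bound}

\begin{proof}[Proof of Lemma~\ref{lem:dev}]
Up to sign and an additive constant, $\Phi_e(z)=g(\ell_e(z))$, where $g$ is $\min\{\cdot,L\}$ or $\log$. In both cases, $g:[1,\Lambda]\to[0,L]$ is concave, nondecreasing, and $1$-Lipschitz. Put $\ell^0:=\ell(z^0)$ and $Q:=\widehat P-P$.

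\medskip\noindent\emph{1. Decomposition into expanders.}
This standard decomposition is used only in the analysis. For each power of two $k\le\Lambda$, consider the edges with $\ell^0_e\in[k,2k)$, weighted by $P$. Repeat the following operations as long as one applies.
\begin{itemize}
\item If a vertex has positive weighted degree less than $1/N$, discard its edges.
\item Otherwise, if a component has a cut of conductance less than $c_1/L$, set the edges of that cut aside.
\end{itemize}
The discarded weight is at most $2n/N$. Charge each cut to the side of smaller volume. An edge is charged $O(L)$ times, since volumes lie between $1/N$ and $2n$. For a small constant $c_1$, at most half of the weight is therefore set aside.

Call the remaining graph a \emph{layer}, and repeat with the edges set aside. After $O(L)$ layers, their weight is at most $1$, and we discard them. Over all $k$, there are $O(L^2)$ layers, and the discarded weight is $O(L^2n/N)$. The discarded edges contribute $\tO(n/N)$ to the expected supremum.

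It suffices to treat one layer, with scale $k$ and weighted degrees $p_x\ge1/N$. All sums below range over this layer. Write $\|f\|_p^2:=\sum_xp_x|f_x|^2$.

Given $z$, let $\phi$ be $z-z^0$ shifted on each component so that $0$ is a $p$-weighted median. Then $\ell_{uv}(z)=\ell^0_{uv}+\phi_u-\phi_v$. Put $\mu_x:=\min\{1,|\phi_x|/k\}$. Apply Cheeger's inequality to the restrictions of $\mu$ to $\{\phi>0\}$ and to $\{\phi<0\}$. This gives
\begin{equation}\label{eq:cheeger}
\|\mu\|_p^2\le O(L^2)\sum_{uv}P_{uv}\min\Bigl\{1,\frac{(\phi_u-\phi_v)^2}{k^2}\Bigr\}
\le O(L^2)\sum_eP_e\,d_e(z,z^0).
\end{equation}

\medskip\noindent\emph{2. A bilinear bound.}
We claim that, for every $\omega\in\mathbb R$, there is a random variable $\Xi(\omega)\ge0$ with $\E\Xi(\omega)^2=O(L^2n/N)$ such that, for all complex vectors $f,f'$,
\begin{equation}\label{eq:bilinear}
\Bigl|\sum_{uv}Q_{uv}e^{i\omega\ell^0_{uv}}f_uf'_v\Bigr|
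\le\Xi(\omega)\min\bigl\{\|f\|_p\|f'\|_\infty,\ \|f\|_\infty\|f'\|_p\bigr\}.
\end{equation}
By symmetry, it is enough to prove the first bound. Put $q_v:=1+\sum_uP_{uv}/p_u$, so that $\sum_vq_v\le2n$. For a matching $M$, define a matrix supported on the layer by
\[
Y(M)_{uv}:=\frac{M_{uv}e^{i\omega\ell^0_{uv}}}{\sqrt{p_uq_v}}.
\]
Let $\overline Y$ be its empirical average minus its true mean. The left side of \eqref{eq:bilinear} is at most $\sqrt{2n}\,\|\overline Y\|\,\|f\|_p\|f'\|_\infty$.

Because $M$ is a matching, $\|Y(M)\|\le\sqrt N$, and both $\E[YY^*]$ and $\E[Y^*Y]$ are diagonal with entries at most $1$. For independent samples, the matrix Bernstein inequality~\cite[Theorem~1.6]{Tro12} gives
\[
\Pr\bigl[\|\overline Y\|\ge y/\sqrt N\bigr]\le2n\exp\Bigl(-\frac{y^2/2}{1+2y/3}\Bigr).
\]
Hence $\E\operatorname{tr}(\overline Y\,\overline Y^*)^L\le O(L^2/N)^L$. This trace is a sum of at most $(nN)^{2L}$ products of $2L$ factors. Each factor is a function of one sample and has modulus at most $2$. Passing to nearly independent samples changes the expectation by at most $(2nN)^{2L}e^{-10L^2}\le N^{-L}$. Thus $\E\|\overline Y\|^2=O(L^2/N)$, which proves the claim.

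\medskip\noindent\emph{3. Fourier representations.}
Let $G$ agree with $g$ on $[1,\Lambda]$ and fall linearly to zero over a unit interval on each side. Let $G_k$ agree with $g$ on $[k/2,5k/2]\cap[1,\Lambda]$ and fall linearly to zero over an interval of length $k$ on each side.

The functions $G$, $G'$, and $G_k$ have total variation $O(L)$. By concavity, $g'(y)\le\min\{1,L/(y-1)\}$, so $G_k'$ has total variation $O(L/k)$. Write $G(y)=\int\widehat G(\omega)e^{i\omega y}\,d\omega$, and likewise for $G_k$. Integration by parts gives
\[
|\widehat G(\omega)|\le O(L)\min\{\Lambda,|\omega|^{-1},\omega^{-2}\},\qquad
|\widehat G_k(\omega)|\le O(L)\min\{|\omega|^{-1},k^{-1}\omega^{-2}\}.
\]
Consequently,
\begin{equation}\label{eq:fourier}
\int|\widehat G|=O(L^2),\qquad
\int_{|\omega|\le N}k|\omega|\,|\widehat G_k|=O(L^2),\qquad
\int_{|\omega|>N}|\widehat G_k|=O(L/N).
\end{equation}

\medskip\noindent\emph{4. Combining the bounds.}
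Let $\chi_x$ be the indicator of $|\phi_x|\le k/4$, so that $1-\chi_x\le4\mu_x$. Split the sum
\[
\Sigma(z):=\sum_{uv}Q_{uv}\bigl(g(\ell_{uv}(z))-g(\ell^0_{uv})\bigr)
\]
into three parts, using $1=(1-\chi_u)+\chi_u(1-\chi_v)+\chi_u\chi_v$.

In the first two parts, substitute
\[
g(\ell_{uv}(z))-g(\ell^0_{uv})
=\int\widehat G(\omega)e^{i\omega\ell^0_{uv}}\bigl(e^{i\omega\phi_u}e^{-i\omega\phi_v}-1\bigr)\,d\omega.
\]
By \eqref{eq:bilinear}, each part has modulus at most $8\|\mu\|_p\int|\widehat G|\,\Xi$.

In the third part, both slacks lie in $[k/2,5k/2]\cap[1,\Lambda]$, so we may use $G_k$ instead. Write
\[
e^{i\omega\phi_u}e^{-i\omega\phi_v}-1=(e^{i\omega\phi_u}-1)e^{-i\omega\phi_v}+(e^{-i\omega\phi_v}-1),
\]
and note that $\chi_x|e^{\pm i\omega\phi_x}-1|\le k|\omega|\mu_x$. By \eqref{eq:bilinear}, the frequencies $|\omega|\le N$ contribute at most $2\|\mu\|_p\int_{|\omega|\le N}k|\omega|\,|\widehat G_k|\,\Xi$. Since $\sum_e|Q_e|\le2n$, the remaining frequencies contribute $O(Ln/N)$.

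Therefore $|\Sigma(z)|\le\Xi_0\|\mu\|_p+O(Ln/N)$, where $\Xi_0$ does not depend on $z$. By \eqref{eq:fourier} and Minkowski's inequality, $\E\Xi_0^2=O(L^6n/N)$. Finally, \eqref{eq:cheeger} and the AM--GM inequality give
\[
|\Sigma(z)|\le\epsilon_0\sum_eP_e\,d_e(z,z^0)+O(L^2)\,\Xi_0^2/\epsilon_0+O(Ln/N).
\]
Summing over the layers completes the proof.
\end{proof}

\section{Fast sampling of matchings}\label{sec:sampling}

\begin{proof}[Proof of Lemma~\ref{lem:sampler}]
Put $\eta:=e^{-11L^2}$ and $J:=ne^L/\eta$. Write $\pi_i:=\pi_{W_i}$, and let $\nu_i$ be the stationary law in Fact~\ref{fact:dyn} for $W_i$. Conditioned on being a matching, $\nu_i$ equals $\pi_i$.

Map an assignment to a matching by keeping the first row assigned to each column. The assignments mapped to $M$ have total weight at most $W_i(M)(1+a_i/J)^n$. Hence $\nu_i$ gives matchings probability at least $e^{-\eta}$.

Let $\pi_0$ be the point mass at the empty matching. Since $a_1\le1/n$, we have $\pi_1(\emptyset)\ge1/e$. Together with \eqref{eq:warm}, this gives
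\begin{equation}\label{eq:three}
\sum_M\frac{\pi_{i-1}(M)^2}{\nu_i(M)}\le3\qquad(1\le i\le m).
\end{equation}

Start with $M_0=\emptyset$. At step $i$, run the dynamics for $W_i$ from $M_{i-1}$ for time $T:=\log(1/\eta)$. Let $M_i$ be the result if it is a matching, and $\emptyset$ otherwise. Denote this transition kernel by $\mathsf K_i$. If $|f|\le1$, then \eqref{eq:three} and the spectral gap give
\[
\bigl\|(f\pi_{i-1})\mathsf K_i-(\E_{\pi_{i-1}}f)\,\pi_i\bigr\|_1\le\sqrt3\,\eta+2\eta\le4\eta.
\]
Multiplication by $f_i$ and application of $\mathsf K_i$ are contractions in $\ell_1$. By induction, the error in Definition~\ref{def:near} is at most $4m\eta\le e^{-10L^2}$.

For the running time, let $U_s$ be the number of unassigned rows at time $s$ of step $i$. Suppose first that the step starts from $\pi_{i-1}$. The dynamics does not increase the $L^2(\nu_i)$ norm of the density, so \eqref{eq:three} and \eqref{eq:holes} give
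\[
\E U_s\le\sqrt{3\,\E_{\nu_i}U^2}=O(1+h(W_i)).
\]
The actual initial law is within $4m\eta$ of $\pi_{i-1}$, and $U_s\le n$, so the same bound holds for it.

We count resamplings by the balance argument of~\cite[Section~7.4]{CGVY26}. Unassigned rows are resampled at total rate $U_s$. The expected number of resamplings that return $*$ is therefore $\E[U_T-U_0]+\int_0^T\E U_s\,ds$. Each resampling returns $*$ with conditional probability at least $1/(1+a_i)$. Thus the expected number of resamplings is $O(T(1+a_i)(1+h(W_i)))$, and Fact~\ref{fact:dyn} gives the stated time.

For \eqref{eq:batch}, use the matrices $sW$, where $s$ grows from $1/(na)$ to $1$ by factors of at most $1+n^{-1/2}$. Then repeat $W$ a further $N$ times. By \eqref{eq:holes}, $sa(1+h(sW))\le a(1+h(W))$ at every step.
\end{proof}

\section{Proofs of the permanent approximation guarantees}\label{sec:final}

\subsection{Phase 2: from a scaling to anchor weights}

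\begin{proof}[Proof of Lemma~\ref{lem:two}]
Put $\Gamma_0:=\sqrt n/10$, and let $\mathbf J$ be the $n\times n$ all-ones matrix. For $0\le y\le t^2$, add $n$ dummy rows and $n$ dummy columns to form
\[
C_y:=\begin{pmatrix}B&(y/n)\mathbf J\\ \mathbf J&\mathbf J\end{pmatrix}.
\]
Grouping the perfect matchings by their restriction to $B$ gives
\begin{equation}\label{eq:pad}
\per C_y=n!\sum_MB(M)\,y^{j(M)}\,\omega_{j(M)},\qquad
\omega_j:=\prod_{i=0}^{j-1}(1-i/n).
\end{equation}
Our anchor is a dummy \emph{column} $r$. We apply Fact~\ref{fact:refine} to the transpose, and we return the transpose at the end.

\medskip\noindent\emph{1. Initial weights.}
Let $y=t^2$, and let $p_u$ be the fraction of the sum in \eqref{eq:pad} that comes from matchings with $u\notin M$. The dummy columns are interchangeable, as are the dummy rows. Hence the ideal anchor weight is $y/p_u$ for an original row $u$, and $n/(1-\sum_up_u/n)$ for a dummy row.

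With expectations taken under $\pi_{B/t^2}$,
\[
p_u=\E[\omega_j\mathbf 1_{u\notin M}]/\E[\omega_j].
\]
By \eqref{eq:holes}, $j$ is a sum of independent Bernoulli variables with mean at most $\Gamma_0$. Thus $\Pr[j>\sqrt n]\le2^{-\sqrt n}\le t^2/4$. For $j\le\sqrt n$, we have $\omega_j\ge1/2$. Since the rows of $B$ sum to one, $\Pr[u\notin M]\ge1/(1+t^{-2})$. It follows that
\[
\E[\omega_j\mathbf 1_{u\notin M}]\ge t^2/8,\qquad
\E[\omega_j]\ge1/4,\qquad
\sum_up_u\le4\Gamma_0.
\]
In particular, $n$ is a rough weight for every dummy row.

By Chebyshev's inequality, a batch of $O(t^{-2})$ nearly independent samples estimates any one of these expectations within relative error $1/20$, with probability $3/4$. Medians over $O(\log n)$ independent batches give rough weights for all rows with probability $0.995$. By \eqref{eq:batch}, this takes expected time $\tO(n^2+t^{-4}\Gamma_0)=\tO(n^{5/2})$.

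\medskip\noindent\emph{2. Decreasing $y$.}
Write $y=t^2e^{-\beta}$. Let $g(\beta)$ be $\log\per C_y$ or one of the functions $\log\per C_y^{u,r}$. Each such $g$ is convex and nonincreasing, with $-g'\le n$.

We claim that each has total decrease at most $\Delta:=\Gamma_0+2\log n$. At $y=t^2$, we have $\per C_y\le n!\,e^{\Gamma_0}\per B$. The minor of an original row equals $p_u\per C_y/t^2$, and the minor of a dummy row is at most $\per C_y$. At $y=0$, the three quantities are, respectively,
\[
n!\per B,\qquad n!\sum_v\per B^{u,v}\ge n!\per B,\qquad (n-1)!\per B.
\]
Since $t\ge1/n$, the claim follows.

We use the schedule of~\cite{GLYYZ26}, as in~\cite[Section~8.1]{CGVY26}. Convexity gives $-g'(\beta)\le\min\{n,\Delta/\beta\}$. A step from $\beta$ to $\beta+\frac14\max\{1/n,\beta/\Delta\}$ therefore changes every ideal anchor weight by a factor of at most $e^{1/4}$. As $\sqrt2e^{1/4}<2$, accurate weights remain rough after the step.

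Alternate these steps with Fact~\ref{fact:refine} until $\beta\ge\Gamma_0+\log(10/\varepsilon)$. This takes $\tO(\sqrt n)$ steps, each of cost $\tO(n^2)$ with $\delta=n^{-2}$. At the end, \eqref{eq:pad} gives
\[
0\le\per C_y/n!-\per B\le e^{-\beta}e^{\Gamma_0}\per B\le\frac\varepsilon{10}\per B.\qedhere
\]
\end{proof}

\subsection{Phase 3: estimating the permanent}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
In this proof, $n$ denotes the order of the given matrix. Rescale it to the matrix $B$ of Fact~\ref{fact:balance}, and put $Z(a):=\sum_MB(M)a^{-j(M)}$. Define
\[
a_0:=\frac\varepsilon{100n},\qquad
a_{i+1}:=\min\bigl\{(1+1/H(a_i))a_i,\ 8n^2\bigr\},
\]
and stop at $a_m=8n^2$. Let $Y_i:=(a_i/a_{i+1})^{j}$ for $i<m$, and let $Y_m:=\mathbf 1_{j=0}$. With $Y_i$ evaluated under $\pi_{a_iB}$,
\[
\per B=Z(a_0)\prod_{i=0}^m\E Y_i,\qquad 1\le a_0^nZ(a_0)\le e^{\varepsilon/100}.
\]
Every $\E Y_i$ is at least $1/e$. For $i<m$ this follows from Jensen's inequality, and for $i=m$ from $\sum_k\zeta_k\le8n^2$. For $i<m$, \eqref{eq:holes} also gives $\Var Y_i\le H(a_i)^{-2}\Var j\le1/H(a_i)$.

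The schedule meets $O(L)$ dyadic intervals, and $[a,2a)$ contains $O(H(a))$ of its points. Hence $\sum_i\Var Y_i=O(L)$.

Use Lemma~\ref{lem:sampler} to draw $N=\Theta(L\varepsilon^{-2})$ samples at every $a_i$, all nearly independent. Let $e_i$ be the relative error of the empirical mean of $Y_i$. Both $\E\sum_ie_i^2$ and $\E(\sum_ie_i)^2$ are $O(L/N)$. If the constant in $N$ is large, then with probability $0.95$,
\[
\Bigl|\sum_ie_i\Bigr|\le\frac\varepsilon{10},\qquad \sum_ie_i^2\le\frac{\varepsilon^2}{100}.
\]
In that case $|\log\prod_i(1+e_i)|\le\varepsilon/5$. Thus $a_0^{-n}$ times the product of the empirical means estimates $\per B$ within relative error $\varepsilon/2$.

For $a\le8n^2$, we have $H(a)(n+aH(a))=O(n^2)$. Each dyadic interval therefore costs $\tO(Nn^2)$, which proves the time bound.
\end{proof}

\subsection{Proofs of the main results}\label{sub:main}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
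We may assume that $\varepsilon\le1/4$ and $A\ne0$. Normalize the largest entry to $1$, and let $m_0$ be the smallest nonzero entry. Either $\per A=0$ or $\per A\ge m_0^n$.

Replace every zero by $\varepsilon m_0^n/(10\,n!)$. This increases the permanent by at most $\varepsilon m_0^n/10$. The new entries lie in $[e^{-b},1]$ with $b=O(n\beta+n\log n+\log(1/\varepsilon))$, where $\beta=1$ for $0/1$ matrices. Hence $L=O(\log(2n\beta/\varepsilon))$.

Apply Lemmas~\ref{lem:one}, \ref{lem:two}, and~\ref{lem:three} in turn. Then undo the known scaling factors and the factor $n!$. Abort and return zero if a phase exceeds twenty times the bound on its expected running time. By Markov's inequality, the total failure probability is at most $0.01+0.01+0.05+3/20<1/4$.

Suppose that no failure occurs. If $\per A>0$, the ratio of the estimate to $\per A$ lies between $1-\varepsilon/2$ and $(1+\varepsilon/10)^2(1+\varepsilon/2)\le1+\varepsilon$. If $\per A=0$, the estimate is less than $m_0^n/2$. We return zero when the estimate is less than $m_0^n/2$, and otherwise return the estimate, reversing the initial normalization. The total time is $\tO(n^{5/2}+n^2\varepsilon^{-2})$.
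\end{proof}

\end{document}
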